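\documentclass[10pt,oneside]{amsart}
\usepackage[a4paper,total={5.7in,8.6in}]{geometry}
\usepackage{amssymb}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem*{coro*}{Corollary}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\esc}{esc}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\len}{length}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathbb L}
\newcommand{\dH}{d_{\mathrm H}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\bQ}{\overline Q}

\title[Generic Escape from Low Entropy]{Braid Stability at Every Distance and Generic Escape from Low Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
On every closed symplectic surface, the iterates of a generic Hamiltonian diffeomorphism leave the maps of bounded topological entropy at linear speed in the Hofer metric. Precisely, for $\phi$ in a set that is open and dense in both the Hofer and the $C^1$ topology, there is $c>0$ such that
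$$\dH(\phi^n,\Ent_{\le\alpha})\ge cn-\alpha\qquad(n\ge1,\ \alpha\ge0).$$
This set is also $C^\infty$-dense among the maps with a non-hyperbolic periodic point. Earlier work produced special examples, and gave a single map with escaping iterates only on the sphere. The proof combines a braid stability theorem in link Floer homology with Gambaudo--Ghys quasimorphisms.
\end{abstract}
\maketitle

\section{Introduction}
Throughout, $(S,\omega)$ is a closed connected symplectic surface of genus $g\ge0$ and area one, and all maps are smooth. A Hamiltonian $H:[0,1]\times S\to\R$ generates a flow $\phi_H^t$ through $\omega(X_{H_t},\cdot)=-dH_t$. We write $H\#F$ and $\overline F$ for the Hamiltonians generating $\phi_H^t\phi_F^t$ and $(\phi_F^t)^{-1}$. Put
$$E(H)=\int_0^1(\max H_t-\min H_t)\,dt.$$
The Hofer distance $\dH(\phi,\psi)$ is the infimum of $E(H-K)$ over all $H$ and $K$ with time-one maps $\phi$ and $\psi$. It is a bi-invariant metric on $\Ham(S)$, and it is continuous in the $C^1$ topology. We denote by $\Ent_{\le\alpha}$ the set of $\psi\in\Ham(S)$ with $\htop(\psi)\le\alpha$.

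\subsection{Braids of Chords}
We call a union $L$ of $d$ disjoint circles in $S$ a \emph{monotone link} if the following holds. Some $g$ of the circles cut $S$ into a connected planar surface. The other $d-g\geq 2$ lie in a disk that misses these. Finally, there are $\lambda,\eta>0$ such that
\begin{equation}\label{eq:monotone}
\area(B)+2\eta\,(e(B)-1)=\lambda
\end{equation}
for each component $B$ of $S\setminus L$, where $e(B)$ is the number of ends of $B$.

Let $X=\Sym^d(S)$, let $\Delta\subset X$ be the diagonal, and let $\LL\subset X\setminus\Delta$ be the torus of configurations with one point on each circle. Fix $P\in\LL$. The braid group is $B_d(S)=\pi_1(X\setminus\Delta,P)$, with products written like compositions of maps. A \emph{half twist} is a braid represented by a meridian of the smooth part of $\Delta$, with either orientation. A \emph{chord} of $H$ is a path $t\mapsto\phi_H^t(z)$ in $X\setminus\Delta$ with both ends on $\LL$. Joining its ends to $P$ by any paths in $\LL$ gives a \emph{chord braid} of $H$.

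\subsection{An Application: Generic Escape from Low Entropy}
Define the \emph{escape rate} of $\phi\in\Ham(S)$ by
$$\esc(\phi)=\inf_{n\ge1}\ \inf_{\psi\in\Ham(S)}\frac{\dH(\phi^n,\psi)+\htop(\psi)}{n}.$$
Thus
\begin{equation}\label{eq:escape}
\dH(\phi^n,\Ent_{\le\alpha})\ge \esc(\phi)\,n-\alpha\qquad\text{for all }n\ge1,\ \alpha\ge0.
\end{equation}

\begin{thmA}\label{thm:A}
Let $S$ have any genus, and let $\mathcal E=\{\phi\in\Ham(S)\mid\esc(\phi)>0\}$.
\begin{enumerate}
\item $\mathcal E$ is open and dense in the Hofer topology and in the $C^1$ topology.
\item $\mathcal E$ is $C^\infty$-open, and its $C^\infty$-closure contains every Hamiltonian diffeomorphism with a non-hyperbolic periodic point.
\end{enumerate}
\end{thmA}

\begin{coro*}
On a compact connected symplectic surface with non-empty boundary, the escape rate is positive on a $C^\infty$-open and dense set of Hamiltonian diffeomorphisms generated with support in the interior.
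\end{coro*}

That the distance to $\Ent_{\le\alpha}$ is unbounded was shown by Chor and Meiwes \cite{CM} for $g\ge2$, and by Grunder \cite{Gr} for $g=1$, building on the braid stability of Alves and Meiwes \cite{AM}. Both proofs use sequences of eggbeater maps. For $g=0$, Polterovich and Shelukhin \cite[Theorem 1.4 and \S8.2]{PS} recently found a map with positive escape rate. Theorem~\ref{thm:A} implies these three statements. As far as we know, no map with positive escape rate was known in positive genus, and genericity is new in every genus.

Both linear orders in \eqref{eq:escape} are best possible: the left side is at most $n\,\dH(\phi,\mathrm{id})$, and it vanishes once $\alpha\ge n\htop(\phi)$. Genericity cannot be replaced by positive entropy. Indeed, if $\psi$ displaces the support of $A$, then the iterates of $A\psi A^{-1}\psi^{-1}$ stay within $2\dH(\psi,\mathrm{id})$ of the identity.

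We do not prove that $\mathcal E$ is $C^\infty$-dense in all of $\Ham(S)$. By (2), a failure would require a $C^\infty$-open set of Hamiltonian diffeomorphisms all of whose periodic points are hyperbolic. Such sets are expected not to exist, but this is an open problem; compare \cite[\S1.7]{BT}.

\subsection{Braid Stability at Every Distance}
A large perturbation may destroy a braid. However, some chord braid survives up to a controlled number of half twists. Below, $\gamma_L$ is the spectral norm of link Floer homology, recalled in Section~\ref{sec:floer}.

\begin{thmA}\label{thm:B}
Let $L$ be a monotone link and let $H,K,F_1,\dots,F_r$ be Hamiltonians, $r\ge0$. There are chord braids $b_H,b_K,b_1,\dots,b_r$ of these Hamiltonians and half twists $\tau_1,\dots,\tau_m$ such that
$$b_K=b_H\,b_1\cdots b_r\,\tau_1\cdots\tau_m,\qquad
\eta m\le d\,E(H\#F_1\#\cdots\#F_r-K)+\sum_{i=1}^r\gamma_L(F_i).$$
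\end{thmA}

For $r=0$ and four circles on the sphere this is the Strip Lemma of \cite{PS}, and our proof extends the one given there. The factors $F_i$ are what allows us to treat maps that preserve no link. Earlier Hofer estimates for braids from link Floer homology appear in \cite{Mo,Ch,MoT}.

\subsection{Gambaudo--Ghys Quasimorphisms}
Let $p\subset S$ consist of $k\ge3$ points, with $k\ge4$ if $g=0$. Let $\Mod(S,p)$ be the group of orientation-preserving mapping classes that preserve the set $p$. We call a homogeneous quasimorphism $q$ on it \emph{admissible} if it vanishes on all Dehn twists. Let $\Omega\subset S$ be the interior of a symplectically embedded closed square. Following Gambaudo and Ghys \cite{GG}, one averages $q$ over the braids traced by $k$ points. This gives a homogeneous quasimorphism $\Phi_q$ on the compactly supported group $\Ham_c(\Omega)$; see Section~\ref{sec:GG}. Quasimorphisms of this kind are in general not Hofer continuous \cite{Kh}. Nevertheless they detect escape.

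\begin{thmA}\label{thm:C}
Let $q$ be admissible. Suppose that $\phi,\phi'\in\Ham(S)$ and $A,A'\in\Ham_c(\Omega)$ satisfy $\phi^{-n}(\phi')^n=A^{-n}(A')^n$ for all $n\ge1$. If $\Phi_q(A)\ne\Phi_q(A')$, then $\phi$ or $\phi'$ has positive escape rate. In particular, $\esc(A)>0$ whenever $\Phi_q(A)\neq0$.
\end{thmA}

\subsection{Elements of the proofs}
\subsubsection{The Average}
We average $q$ over all sub-braids with $k$ strands of a braid with $d$ strands. One half twist changes the average by $O(1/d)$. We use links with $\eta$ of order $1/d$, and factors $F_i$ supported in $\Omega$, whose spectral norm is bounded by a theorem of Mak and Trifa \cite{MT}. Each factor in Theorem~\ref{thm:B} then costs $O(d)$ half twists, which is a bounded error in the average. If the link is equidistributed, the average over a chord of $F_i$ is $\Phi_q(\phi_{F_i}^1)$, again up to a bounded error. For long factors these errors become negligible.

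\subsubsection{The Perturbation}
Near an elliptic point we create four periodic islands that form a prescribed braid. We then move a little area between the islands. This perturbation is $C^\infty$-small, and it changes $\Phi_q$ by a polynomial whose top coefficient depends only on the prescribed braid. The unknown dynamics around the islands therefore cannot cancel the change.

\subsection*{Organization of the paper:} Section~\ref{sec:prep} contains the group theory and the entropy estimate. Theorems~\ref{thm:B}, \ref{thm:C} and \ref{thm:A} are proved in Sections~\ref{sec:floer}, \ref{sec:GG} and \ref{sec:app}. The Appendix shows that maps with a non-hyperbolic periodic point are $C^1$-dense.

\section{Some Preparation: Quasimorphisms of Braids}\label{sec:prep}
In this section we construct an admissible quasimorphism, transfer it to braids with many strands, and bound it by entropy. Recall that a homogeneous quasimorphism is invariant under conjugation and additive on commuting elements. A quasimorphism with defect $D$ differs from its homogenization by at most $D$.

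\subsection{Admissible Quasimorphisms}
An admissible $q$ vanishes on multitwists, that is, on products of powers of twists about disjoint curves. It also vanishes on the stabilizer of a pants decomposition, since each element of the stabilizer has a power that is a multitwist.

A disk containing $j$ of the marked points gives a homomorphism from the Artin braid group $B_j$ to $\Mod(S,p)$. Any two such disks differ by a mapping class. So the pullback $q_j$ of $q$ to $B_j$ is well defined. Consider the pure braid
$$\beta=\sigma_1^{2}\sigma_2^{-4}\sigma_1^{6}\sigma_2^{-2}\sigma_1^{4}\sigma_2^{-6}\in B_3.$$

\begin{lemma}\label{lem:q}
Let $k=3$ if $g\ge1$ and $k=4$ if $g=0$. There is an admissible $q$ with $q_3(\beta)\ne0$.
\end{lemma}
\begin{proof}
We use the following case of the main theorem of \cite{BBF}. Suppose that a mapping class has exactly one pseudo-Anosov component, and that no non-zero power of this component is conjugate to its inverse. Then its stable commutator length is positive. By Bavard duality \cite{Ba}, some homogeneous quasimorphism does not vanish on it.

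The class $\beta$ is supported on a sphere with four ends. The mapping class group of this sphere maps to $\mathrm{PSL}_2(\mathbb Z)$, with $\sigma_1\mapsto\mathsf R=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\sigma_2^{-1}\mapsto\mathsf L=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. The image of $\beta$ is $\mathsf R^2\mathsf L^4\mathsf R^6\mathsf L^2\mathsf R^4\mathsf L^6$. It is hyperbolic, so $\beta$ is pseudo-Anosov on its support.

Hyperbolic conjugacy classes correspond to cyclic words containing both $\mathsf R$ and $\mathsf L$. Inversion reverses the word and exchanges the two letters. The cyclic sequences of exponents $(2,4,6,\dots)$ and $(6,4,2,\dots)$ differ, so no positive power of the image is conjugate to its inverse. A conjugation in $\Mod(S,p)$ that inverts a power of the component would preserve its support, and would induce such a conjugation. We thus obtain a homogeneous quasimorphism $q'$ with $q'(\beta)\ne0$.

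Take the reflection of the disk that induces $\sigma_1\mapsto\sigma_2^{-1}$ and $\sigma_2\mapsto\sigma_1^{-1}$. Extend it to an orientation-reversing homeomorphism $\iota$ of $(S,p)$, and put $q(h)=q'(h)+q'(\iota h\iota^{-1})$. The word $\iota\beta\iota^{-1}$ is a cyclic permutation of $\beta$, so $q(\beta)=2q'(\beta)$. For a Dehn twist we have $\iota T_c\iota^{-1}=T_{\iota(c)}^{-1}$. The curve $\iota(c)$ has the same topological type as $c$, so $q(T_c)=0$.
\end{proof}

From now on $q$ is any admissible quasimorphism, and $D$ is its defect. Fix a metric on $S$ and a smooth pants decomposition $c$ of $S\setminus p$.

\begin{lemma}\label{lem:length}
There is $C$ such that $|q([h])|\le C(1+\log^+\len h(c))$ for every orientation-preserving diffeomorphism $h$ of $(S,p)$.
\end{lemma}
\begin{proof}
The group $\Mod(S,p)$ acts on the connected pants graph with finitely many orbits of vertices and edges. A path of length $n$ from $c$ to $h(c)$ therefore writes $[h]$ as a product of $n$ elements of a fixed finite set and $n+1$ elements of vertex stabilizers. Hence $|q([h])|\le C(n+1)$.

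By Lackenby and Yazdi \cite{LY}, two pants decompositions with intersection number $i$ are at distance at most $C(1+\log^+i)$. Finally, $i(c,h(c))\le C\len h(c)$. This follows from the coarea formula in an annular neighborhood of $c$ that misses $p$.
\end{proof}

\subsection{Averaging over Sub-braids}
Let $L$ be a monotone link with $d\ge k$. For each $k$-element subset $I\subset P$, choose a path $\ell_I$ of configurations from $p$ to $I$. The strands of $b\in B_d(S)$ that start in $I$ form a path from $I$ to $b(I)$. Close it up with $\ell_I$ and $\ell_{b(I)}$, and let $b_I\in\Mod(S,p)$ be the mapping class obtained by pushing $p$ along the resulting loop. Then $(bb')_I=b_{b'(I)}\,b'_I$. Hence
$$Q(b)=\binom dk^{-1}\sum_I q(b_I)$$
is a quasimorphism with defect at most $D$.

Let $\bQ$ be its homogenization, so that $|Q-\bQ|\le D$. On pure braids $Q$ is homogeneous and independent of the paths $\ell_I$. Therefore $\bQ$ is independent of these paths, and it is compatible with a change of base point.

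\begin{lemma}\label{lem:Q}
\begin{enumerate}
\item If $\tau$ is a half twist, then $|Q(b\tau)-Q(b)|\le 8kD/d$.
\item If $b$ and $b'$ are chord braids of the same chord, then $|\bQ(b)-\bQ(b')|\le4D$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Write $\tau=w\sigma w^{-1}$, where $\sigma$ exchanges two points of $P$ along an arc and leaves the other points at rest. Substituting $I=w(J)$, we see that $Q(b\tau)$ and $Q(b)$ are the averages over $J$ of
$$q\big((bw)_{\sigma(J)}\,\sigma_J\,(w^{-1})_{w(J)}\big)\quad\text{and}\quad q\big((bw)_J\,(w^{-1})_{w(J)}\big).$$
These terms agree if $J$ contains neither of the two points. The remaining subsets form a $\sigma$-invariant family $\mathcal J$ of proportion at most $2k/d$. Split each product into its factors, at a cost of $3D$ for each $J\in\mathcal J$. Summed over $\mathcal J$, everything cancels except $\sum_{\mathcal J}q(\sigma_J)$. Now $\sigma_{\sigma(J)}\sigma_J=(\sigma^2)_J$ is trivial or a Dehn twist, up to sign. So $|q(\sigma_J)+q(\sigma_{\sigma(J)})|\le D$, and the total error is at most $4D|\mathcal J|$.

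(2) We have $b'=sbs'$, where $s$ and $s'$ are loops in $\LL$. Their sub-braids push points along disjoint circles, and so give multitwists. Hence $Q(s)=Q(s')=0$ and $|Q(b)-Q(b')|\le2D$.
\end{proof}

\subsection{Chords and Entropy}
The next argument follows Brandenbursky and Marcinkowski \cite{BM}. It uses Yomdin's theorem \cite{Yo}: for a smooth compact curve $c'$ and a $C^\infty$ map $\psi$,
$$\limsup_{N\to\infty}\tfrac1N\log\len\psi^N(c')\le\htop(\psi).$$

\begin{lemma}\label{lem:entropy}
There is $C_L$, depending on $L$ and $q$, with the following property. If $\psi\in\Ham(S)$ and $b_N$ is a chord braid of some Hamiltonian generating $\psi^N$, then
$$\limsup_{N\to\infty}\tfrac1N|\bQ(b_N)|\le C_L\,\htop(\psi).$$
\end{lemma}
\begin{proof}
Let $Y$ be the compact set of $k$-point subsets of configurations in $\LL$. For $z_0\in Y$, choose an isotopy from the identity to a map $h_{z_0}$ with $h_{z_0}(p)=z_0$. For $z$ near $z_0$, continue the isotopy inside small disks around $z_0$ that miss $h_{z_0}(c)$. This gives $h_z$ with $h_z(p)=z$ and $h_z(c)=h_{z_0}(c)$. By compactness we obtain maps $h_z$ for all $z\in Y$, coming from a $C^1$-precompact family of isotopies, such that only finitely many multicurves $h_z(c)$ occur.

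By Lemma~\ref{lem:Q}(2), we may assume that the chord is closed up by paths that go at most once around each circle. Each $(b_N)_I$ then has the form $s\,[h_{z'}^{-1}\psi^Nh_z]\,s'$. Here $z$ and $z'=\psi^N(z)$ lie in $Y$, and $s,s'$ lie in a finite set independent of $N$. Lemma~\ref{lem:length} gives
$$|\bQ(b_N)|\le C_L\big(1+\max_{z\in Y}\log^+\len\psi^N(h_z(c))\big).$$
Apply Yomdin's theorem to the finitely many curves involved.
\end{proof}

\section{Braid Stability and Link Floer Homology}\label{sec:floer}
In this section we recall link Floer homology and prove Theorem~\ref{thm:B}. The theory is constructed in \cite[\S\S4--6]{CHMSS}. Our class of links in positive genus is treated in \cite[\S3]{MT} and \cite[\S2]{MoT}. Our sign conventions are those of \cite[\S3]{PS}.

\subsection{The Complex}
A complex structure on $S$ makes $X$ a complex manifold and $\Delta$ a hypersurface. The symplectic form induced on $X\setminus\Delta$ is smoothed in a small neighborhood of $\Delta$. Each component $B$ of $S\setminus L$ defines a class of disks on $\LL$ with Maslov index $2$, area $\area(B)$ and intersection number $2(e(B)-1)$ with $\Delta$. These classes generate all disk classes in homology. So \eqref{eq:monotone} says that
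\begin{equation}\label{eq:maslov}
\omega(u)+\eta\,(u\cdot\Delta)=\tfrac\lambda2\,\mu(u)\qquad\text{for }u\in\pi_2(X,\LL).
\end{equation}

We normalize Hamiltonians to have mean zero. The function $\Sym H_t(z)=\sum_iH_t(z_i)$ is cut off near $\Delta$, away from the moving torus $\phi_H^t(\LL)$. This does not change the chords. Almost complex structures are standard near $\Delta$. Hence all Floer curves are holomorphic near $\Delta$ and intersect it positively.

For non-degenerate $H$, the complex $CF(H)$ is generated by capped chords. It is filtered by the action
$$\mathcal A_H(\hat x)=\int_0^1\Sym H_t(x(t))\,dt-\omega(\hat x)-\eta\,(\hat x\cdot\Delta).$$
Its homology contains a non-zero unit. Let $c(H)$ be the infimum of the filtration levels of cycles representing the unit. This is $d$ times the link spectral invariant, and it extends continuously to all $H$. Put $\gamma_L(F)=c(F)+c(\overline F)$.

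We use two standard operations. In both, $\delta>0$ can be made arbitrarily small.
\begin{enumerate}
\item[(F1)] The continuation map $CF(H)\to CF(K)$ preserves the class of the unit. It counts strips $u$ with boundary on $\LL$. If $u$ has input $\hat x$ and output $\hat y$, then
$$\mathcal A_K(\hat y)+\eta\,(u\cdot\Delta)\le\mathcal A_H(\hat x)+d\int_0^1\max(K_t-H_t)\,dt+\delta.$$
\item[(F2)] The product $CF(H)\otimes CF(F)\to CF(H\#F)$ sends the pair of units to the unit in homology. It counts disks $u$ with three boundary punctures and boundary on $\LL$. If $u$ has inputs $\hat x,\hat z$ and output $\hat y$, then
$$\mathcal A_{H\#F}(\hat y)+\eta\,(u\cdot\Delta)\le\mathcal A_H(\hat x)+\mathcal A_F(\hat z)+\delta.$$
\end{enumerate}
These are the usual energy inequalities for the action without the $\eta$-term. The term $u\cdot\Delta$ appears because the output capping is obtained by gluing $u$ to the input cappings. Dropping this non-negative term gives the familiar estimates
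\begin{equation}\label{eq:spectral}
c(K)\le c(H)+d\int_0^1\max(K_t-H_t)\,dt,\qquad c(H\#F)\le c(H)+c(F).
\end{equation}

\begin{prop}[\cite{CHMSS,MT}]\label{prop:local}
Let $F$ be supported in a disk that contains the contractible circles of $L$ and misses the others. Then $\gamma_L(F)\le(d-g+1)\lambda$.
\end{prop}
\begin{proof}
For $g=0$, the defect of $c$ is at most $(d+1)\lambda$ by \cite[Theorem 7.7]{CHMSS}. Apply this to $F\#\overline F=0$.

For $g>0$ this is \cite[Theorem 5]{MT}. Since areas are normalized differently there, we recall the deduction. Replace the handles by a disk, and increase the area of the component that contained them by $4g\eta$. The contractible circles become a monotone link $L^0$ on a sphere, with the same $\lambda$ and $\eta$. Perturb $F$ slightly to make it non-degenerate. By the K\"unneth theorem \cite[Theorem 6]{MT}, for a suitable complex structure $CF(F)$ is the tensor product of the complex of $L^0$ with the Morse complexes of the other $g$ circles, and the units correspond.

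This identification of generators and differentials does not involve areas. It respects actions up to the size of the perturbation. Indeed, every chord has a capping whose part on $L^0$ stays in the given disk, and for such cappings the actions and indices on the two sides agree. On both sides, \eqref{eq:maslov} determines the action of any other capping from its index. Hence $\gamma_L(F)=\gamma_{L^0}(F)$.
\end{proof}

\subsection{Counting Half Twists}
\begin{lemma}\label{lem:meridian}
Let $u$ be a curve as in \textup{(F1)} or \textup{(F2)}. The loop in $X\setminus\Delta$ formed by its boundary arcs and asymptotic chords is a product of $u\cdot\Delta$ half twists.
\end{lemma}
\begin{proof}
The boundary and the chords miss $\Delta$, and $u$ is holomorphic near $\Delta$. So $u^{-1}(\Delta)$ is finite. Near each of its points, translate $u$ by a small generic vector in a holomorphic chart. The result misses the singular locus of $\Delta$, and meets the smooth part transversely in $u\cdot\Delta$ positive points in total. Remove small disks around these points from the domain.
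\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Put $H'=H\#F_1\#\cdots\#F_r$ and
$$e_+=d\int_0^1\max(K_t-H'_t)\,dt,\qquad e_-=d\int_0^1\max(H'_t-K_t)\,dt,$$
so that $e_++e_-=d\,E(H'-K)$. Assume first that all Hamiltonians and partial compositions are non-degenerate.

Choose cycles representing the units of $H,F_1,\dots,F_r$, with levels within $\delta$ of $c(H),c(F_1),\dots,c(F_r)$. Multiply them successively, and apply the continuation map to $CF(K)$. The result represents the unit. It therefore contains a capped chord of action at least $c(K)$. Tracing back its non-zero coefficient, we find one strip and $r$ three-punctured disks with matching ends, whose free inputs occur in the chosen cycles. Let $m$ be their total intersection number with $\Delta$. Adding the inequalities in (F1) and (F2) gives
$$c(K)+\eta m\le c(H)+\sum_ic(F_i)+e_++(2r+2)\delta.$$
On the other hand, \eqref{eq:spectral} gives
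$$c(H)\le c(H')+\sum_ic(\overline{F_i})\le c(K)+e_-+\sum_ic(\overline{F_i}).$$
Together these prove the bound on $m$, up to $(2r+2)\delta$.

Now apply Lemma~\ref{lem:meridian} to each curve. The boundary arcs lie in $\LL$, so we can absorb them into the paths that close up the chords. Conjugates of half twists are half twists, so we can move all half twists to the right. This gives the factorization.

In general, approximate the Hamiltonians in $C^\infty$ by non-degenerate ones, and let $\delta\to0$. Along a subsequence, $m$ is constant and the free chords converge. Chords sufficiently close to a limit chord have the same chord braids as the limit. So the conclusion persists.
\end{proof}

\section{Gambaudo--Ghys Quasimorphisms and Escape}\label{sec:GG}
In this section we define $\Phi_q$, show that fine links compute it up to a bounded error, and prove Theorem~\ref{thm:C}. We begin with the formal properties of the escape rate.

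\begin{lemma}\label{lem:esc}
Put $e(\phi)=\inf_\psi(\dH(\phi,\psi)+\htop(\psi))$. Then $\esc(\phi)=\lim_ne(\phi^n)/n$. Moreover, $\esc(\phi^n)=n\esc(\phi)$ for $n\geq1$, and $|\esc(\phi)-\esc(\phi')|\le\dH(\phi,\phi')$.
\end{lemma}
\begin{proof}
We have $\dH(\phi^m,\psi^m)\le m\,\dH(\phi,\psi)$ and $\htop(\psi^m)=m\htop(\psi)$. Also $e$ is $1$-Lipschitz. Hence $e(\phi^{mn+j})\le m\,e(\phi^n)+j\,\dH(\phi,\mathrm{id})$. So $e(\phi^n)/n$ converges to its infimum, and the other claims follow.
\end{proof}

\subsection{Planar Braids}
Order each configuration of $j\le k$ points in $\Omega$ lexicographically. Join it by a straight line, respecting the order, to a fixed configuration near the center of $\Omega$. Every path of configurations then defines an element of $B_j$.

Call a path \emph{short} if it is a straight line, or if it moves one point along an arc of a convex curve while the others rest. Short paths define only finitely many braids. Indeed, in a generic projection any two strands of the closed-up path cross a bounded number of times.

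For a compactly supported diffeomorphism $A$ of $\Omega$, let $[A;z]\in B_j$ be the braid traced by $z$ under a compactly supported isotopy from the identity to $A$. By Smale's theorem it does not depend on the isotopy, and $[AA';z]=[A;A'z][A';z]$.

\begin{lemma}\label{lem:finite}
The map $z\mapsto[A;z]$ takes finitely many values. It is locally constant on an open set of full measure.
\end{lemma}
\begin{proof}
Cut the isotopy into finitely many steps whose derivatives stay within $1/2$ of the identity. Convex combinations of such maps are injective on $\Omega$. So during each step the trajectory of $z$ is homotopic to a straight line, which proves the first claim. The braid is locally constant wherever the points of $z$, and those of $A(z)$, have distinct first coordinates.
\end{proof}

Let $\widehat\Omega=\Omega\sqcup\{*\}$, where $*$ stands for the rest of $S$. Give it the probability measure $\nu=\omega|_\Omega+(1-\area\Omega)\delta_*$. Suppose that $z\in\widehat\Omega^k$ has $j$ entries in $\Omega$, forming a configuration $z'$. Put $q(A;z)=q_j([A;z'])$. If two entries in $\Omega$ coincide, put $q(A;z)=0$.

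On $\Ham_c(\Omega)$, the map $A\mapsto\int q(A;z)\,d\nu^k$ is a quasimorphism with defect at most $D$. We define $\Phi_q$ to be its homogenization:
$$\Phi_q(A)=\lim_{n\to\infty}\frac1n\int q(A^n;z)\,d\nu^k(z).$$

\subsection{Dyadic Links}
\begin{prop}\label{prop:links}
There is $C$, depending only on $S$ and $q$, with the following property. Given finitely many Hamiltonians with compact support in $\Omega$, there is a monotone link with $d\geq k$ and $\eta d\ge1/C$ such that each of these Hamiltonians $F$ satisfies $\gamma_L(F)\le2$ and
$$|\bQ(b)-\Phi_q(\phi_F^1)|\le C\qquad\text{for every chord braid $b$ of $F$.}$$
\end{prop}
\begin{proof}
\underline{The link.} Let $n$ be large and $d_0=\lceil2^n/\area\Omega\rceil$. Define $v,\eta,\lambda$ by
$$\eta=\frac v{8g+8},\qquad(d_0+1)v+4(1-g)\eta=1,\qquad\lambda=v+2\eta.$$
Then $d_0+\frac12<1/v<d_0+2$. We choose $d_0$ contractible circles by the following rule: a circle whose closed disk contains $j$ of them bounds area $jv+2\eta$.

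Start with the square concentric with $\Omega$ of area $(2^n-1)v+2\eta$. This area is less than $\area\Omega$ and tends to it as $n\to\infty$. Given a rectangle of area $(2^i-1)v+2\eta$ with $i\ge2$, bisect its longer side. Shrink each half about its center to area $(2^{i-1}-1)v+2\eta$, which is possible since $\eta<v/2$. Repeat this down to $i=1$. Replace the boundaries of the resulting $2^n-1$ rectangles by very close smooth convex curves bounding the same areas. We call these the \emph{inner} circles, and the largest one the \emph{root}.

Choose $g$ circles outside $\overline\Omega$ with connected planar complement. In that complement, surround the root by $d_0-2^n+1$ nested circles with the areas prescribed by the rule. In total there are $d=d_0+g$ circles.

A component inside one contractible circle and outside $s$ others has $s+1$ ends and area $\lambda-2s\eta$. The outermost component has $2g+1$ ends and area $1-d_0v-2\eta=\lambda-4g\eta>0$. So the link is monotone. Moreover $\eta d\ge1/(16g+16)$ and $(d_0+1)\lambda\le2$. For large $n$ the root encloses the supports of the given Hamiltonians. Proposition~\ref{prop:local} then gives $\gamma_L(F)\le2$.

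\underline{Equidistribution.} For $z\in\LL$, send the points that are not on inner circles to $*$. Let $\nu_z$ be the resulting empirical probability measure on $\widehat\Omega$. Fix $l$ and let $n\to\infty$. The $2^l$ rectangles of depth $l$ converge to the cells of the $l$-fold bisection of $\Omega$. Each of them contains a proportion of the $d$ circles that tends to $2^{-l}\area\Omega$. Hence $\nu_z\to\nu$ weakly, for any choice of $z\in\LL$ at each stage $n$.

Put $A=\phi_F^1$. By Lemma~\ref{lem:finite}, the function $q(A;\cdot)$ is bounded and $\nu^k$-almost everywhere continuous. Therefore, uniformly in $z\in\LL$,
\begin{equation}\label{eq:equi}
\binom dk^{-1}\sum_{I\subset z}q(A;I)\longrightarrow\int q(A;\cdot)\,d\nu^k\qquad(n\to\infty),
\end{equation}
where again the points not on inner circles are read as $*$.

\underline{The value on a chord.} Consider a chord of $F$ that starts at $z$, and take $z$ as base point. Only the inner points move. Close up the chord by moving each inner point along an arc of its circle, and call the braid $b$.

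A subset $I\subset z$ and its image $b(I)$ have the same outer points and the same number $j$ of inner points. Choose $\ell_I$ in two stages. The first stage depends only on $j$ and on the outer points of $I$. It leads from $p$ to the union of these outer points with the fixed $j$-point configuration near the center of $\Omega$. The second stage is the straight line to the inner points of $I$, which stays in the convex disk bounded by the root.

With this choice, $b_I$ is conjugate to the image of a planar braid. That braid is the product of the trajectory of the inner points of $I$ with at most $k$ short paths. So $|q(b_I)-q(A;I)|\le C$, with $C$ depending only on $q$. Average over $I$ and use \eqref{eq:equi}. For large $n$ we obtain $|Q(b)-\int q(A;\cdot)\,d\nu^k|\le C+1$.

Passing to $\bQ$ and to $\Phi_q$ costs at most $D$ each. By Lemma~\ref{lem:Q}(2), closing up the chord differently costs at most $4D$.
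\end{proof}

\subsection{Detecting Escape}
\begin{proof}[Proof of Theorem~\ref{thm:C}]
Suppose that $\esc(\phi)=\esc(\phi')=0$. In this proof, $C$ denotes constants that depend only on $S$ and $q$.

Fix an integer $T\ge1$. Let $F$ and $F'$ be supported in $\Omega$ and generate $A^{-T}$ and $(A')^T$. Take the link that Proposition~\ref{prop:links} provides for $F$ and $F'$. Let $\varepsilon>0$. By Lemma~\ref{lem:esc}, there are a multiple $n$ of $T$ and maps $\psi,\psi'$ with
$$\dH(\phi^n,\psi)+\htop(\psi)\le\varepsilon n,\qquad\dH((\phi')^n,\psi')+\htop(\psi')\le\varepsilon n.$$

For $N\ge1$ put $r=2nN/T$. Let $F_1,\dots,F_r$ consist of $r/2$ copies of $F$ followed by $r/2$ copies of $F'$, and let $H$ generate $\psi^N$. Then $H\#F_1\#\cdots\#F_r$ generates
$$\psi^NA^{-nN}(A')^{nN}=\psi^N\phi^{-nN}(\phi')^{nN}.$$
This map is within $2\varepsilon nN$ of $(\psi')^N$. So there is $K$ generating $(\psi')^N$ with $E(H\#F_1\#\cdots\#F_r-K)\le3\varepsilon nN$.

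Apply Theorem~\ref{thm:B}. Since $\gamma_L(F_i)\le2$ and $\eta d\ge1/C$, the number of half twists satisfies $m/d\le C(d\varepsilon nN+r)$. By Lemma~\ref{lem:Q}(1) and the quasimorphism property,
$$\Big|\bQ(b_K)-\bQ(b_H)-\sum_i\bQ(b_i)\Big|\le C(d\varepsilon nN+r).$$
By Proposition~\ref{prop:links} and the homogeneity of $\Phi_q$,
$$\Big|\sum_i\bQ(b_i)-nN\big(\Phi_q(A')-\Phi_q(A)\big)\Big|\le Cr.$$
Divide by $nN$ and let $N\to\infty$. Lemma~\ref{lem:entropy} controls $b_H$ and $b_K$, and we find
$$|\Phi_q(A')-\Phi_q(A)|\le\frac CT+(Cd+2C_L)\,\varepsilon.$$
The link does not depend on $\varepsilon$. Let first $\varepsilon\to0$ and then $T\to\infty$. This gives $\Phi_q(A)=\Phi_q(A')$, a contradiction.

For the last assertion, apply the result to the identity and $A$.
\end{proof}

\section{An Application: Elliptic Islands and Generic Escape}\label{sec:app}
We now prove Theorem~\ref{thm:A}, with $k$ and $q$ as in Lemma~\ref{lem:q}. The argument has three steps.
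\begin{enumerate}
\item We describe an open set of disk maps with four elliptic fixed points that realize $\beta$. Such maps appear near every elliptic point after a small perturbation.
\item We show that moving area between the four islands changes $\Phi_q$.
\item We apply Theorem~\ref{thm:C} to the maps before and after this change.
\end{enumerate}

\subsection{Preliminaries: Elliptic Points}
We call a map \emph{integrable} near a fixed point if it has the form $(r,\theta)\mapsto(r,\theta+\rho(r^2))$ in the polar coordinates of a Darboux chart. The following lemma is standard.

\begin{lemma}\label{lem:flat}
Let $w$ be a non-hyperbolic periodic point of $\phi\in\Ham(S)$. After a $C^\infty$-small Hamiltonian perturbation supported near $w$, the point $w$ is elliptic and its first return map is integrable near $w$.
\end{lemma}
\begin{proof}
Compose with a cut-off linear symplectic map close to the identity, so that $w$ becomes elliptic with irrational rotation number. By the Birkhoff normal form and Borel's lemma, the return map agrees to infinite order with an integrable map. The discrepancy has a generating function that is flat at $w$. Cutting this function off at scale $s$ gives a correction that tends to the identity in $C^\infty$ as $s\to0$.
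\end{proof}

Let $\mathbb D$ be the closed unit disk. A \emph{renormalized iterate} of $f$ is a map $\Psi^{-1}f^n\Psi:\mathbb D\to\R^2$, where $\Psi$ is an embedding of a planar disk containing $\mathbb D$, with constant Jacobian.

\begin{thm}[Gelfreich--Turaev \cite{GT}; see also {\cite[\S1.8 and \S2]{BT}}]\label{thm:GT}
Let $f$ be an area-preserving diffeomorphism of a closed disk with an elliptic periodic point. Let $\mathcal V$ be a non-empty $C^\infty$-open set of symplectic embeddings $\mathbb D\to\R^2$. Then $f$ is a $C^\infty$-limit of area-preserving diffeomorphisms that have a renormalized iterate in $\mathcal V$.
\end{thm}

\begin{lemma}\label{lem:model}
There is a non-empty $C^\infty$-open set $\mathcal V$ of symplectic embeddings $G:\mathbb D\to\R^2$ with the following properties.
\begin{enumerate}
\item $G$ preserves a smooth closed disk $W_0\subset\mathbb D$, and is conjugate to an irrational rotation on $\partial W_0$.
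\item $G$ has four elliptic fixed points $w_0,\dots,w_3$ in the interior of $W_0$. The trace of $DG$ at each of them differs from the trace at every other fixed point.
\item Modulo full twists, the mapping class of $G$ on $(W_0;w_0,\dots,w_3)$ is the braid $\beta$ on $w_1,w_2,w_3$, supported in a subdisk that misses $w_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Realize $\beta$ by a Hamiltonian diffeomorphism that is supported in a small subdisk and is the identity near $w_1,w_2,w_3$. Choose $w_0$ outside this subdisk. Compose with small rotations near the four points, and with a rotationally symmetric twist map supported in an outer annulus.

By Moser's twist theorem \cite{Ms}, all $C^\infty$-close symplectic embeddings have a smooth invariant circle close to a chosen Diophantine circle of the twist. The four fixed points and their braid also persist. So (1) and (3) hold on a neighborhood. In this neighborhood, choose a map with finitely many fixed points, and adjust the four traces so that (2) holds. Property (2) is open, because the fixed point set is compact and the $w_i$ are non-degenerate.
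\end{proof}

\subsection{Moving Area between Islands}
Let $A_0\in\Ham_c(\Omega)$ preserve a closed disk $W_0\subset\Omega$. Suppose that it has fixed points $w_0,\dots,w_3$ in the interior of $W_0$ that satisfy Lemma~\ref{lem:model}(3), and that it is integrable on disjoint round disks $U_i\subset\operatorname{int}W_0$ around them. Let $m_i$ be a rotation-invariant smooth $2$-form of integral one supported in the interior of $U_i$. Put
$$\xi=m_1+m_2+m_3-3m_0.$$
This form is $A_0$-invariant and has integral zero. For small $\varepsilon$, Moser's method gives diffeomorphisms $h_\varepsilon$ supported in $\operatorname{int}W_0$, with $h_\varepsilon^*\omega=\omega+\varepsilon\xi$ and $h_\varepsilon\to h_0=\mathrm{id}$ in $C^\infty$. The maps $A_\varepsilon=h_\varepsilon A_0h_\varepsilon^{-1}$ preserve $\omega$, so they lie in $\Ham_c(\Omega)$.

\begin{prop}\label{prop:poly}
The function $\varepsilon\mapsto\Phi_q(A_\varepsilon)$ is a polynomial of degree exactly $k$.
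\end{prop}
\begin{proof}
We have $[A_\varepsilon^n;h_\varepsilon z]=[h_\varepsilon;A_0^nz]\,[A_0^n;z]\,[h_\varepsilon;z]^{-1}$. By Lemma~\ref{lem:finite}, the outer factors take finitely many values. Changing variables, we find
$$\Phi_q(A_\varepsilon)=\lim_{n\to\infty}\frac1n\int q(A_0^n;z)\,d(\nu+\varepsilon\xi)^k(z).$$
This is a pointwise limit of polynomials of degree at most $k$ on an interval. So it is such a polynomial, and the coefficients converge. The coefficient of $\varepsilon^k$ is $\lim\frac1n\int q(A_0^n;z)\,d\xi^k$. By Lemma~\ref{lem:finite} the functions $\frac1nq(A_0^n;\cdot)$ are uniformly bounded, so it suffices to find their limit almost everywhere.

Let $z$ consist of $k$ points on distinct invariant circles in the disks $U_i$. Close up its trajectory under $A_0^n$ by short arcs of these circles. This gives a pure braid whose $q$-value differs from $q(A_0^n;z)$ by an amount bounded in $n$.

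Suppose that two of the points lie in the same $U_i$. Then some invariant circle encloses exactly two points of $z$, and the braid preserves this curve. For $k=3$, a pure planar braid with this property is a multitwist. For $k=4$ and $g=0$, the curve is a pants decomposition. In both cases the limit is zero.

Suppose now that the points lie in distinct disks. Moving them to the centers shows that the limit is the $q$-value of the braid of the corresponding $w_i$. Full twists do not affect this value, since they are Dehn twists that commute with the braid. For $k=3$, the triple $\{w_1,w_2,w_3\}$ gives $q_3(\beta)$, while a triple containing $w_0$ gives a multitwist. The coefficient is therefore $3!\,q_3(\beta)$. For $k=4$, only $\{w_0,\dots,w_3\}$ occurs, and the coefficient is $-3\cdot4!\,q_3(\beta)$. Neither vanishes.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
By Lemma~\ref{lem:esc}, $\mathcal E$ is Hofer-open. Hence it is also open in the $C^1$ and $C^\infty$ topologies. Let $\phi$ have a non-hyperbolic periodic point $w$ of minimal period $l$, and let $\mathcal U$ be a $C^\infty$-open neighborhood of $\phi$. We show that $\mathcal U$ meets $\mathcal E$.

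\underline{Creating the islands.} By Lemma~\ref{lem:flat}, we may assume that $w$ is elliptic and that $\phi^l$ preserves a small closed disk $U$ around $w$, whose first $l$ images are disjoint. Apply Theorem~\ref{thm:GT} to $\phi^l|_U$ and the set $\mathcal V$ of Lemma~\ref{lem:model}. An area-preserving diffeomorphism of $U$ close to the identity extends to a Hamiltonian diffeomorphism close to the identity and supported in a slightly larger disk: extend its generating function and cut off. So we obtain $\phi_0\in\mathcal U$, an integer $n$ and an embedding $\Psi$ into $U$ with $\Psi^{-1}\phi_0^n\Psi\in\mathcal V$.

We use $\Psi$ to regard $W_0$ and the $w_i$ as lying in $S$. If $\Psi$ reverses orientation, then $\beta$ is replaced by its mirror image, which is conjugate to $\beta$. By Lemma~\ref{lem:model}(2), the $w_i$ lie on distinct orbits of $\phi_0$. Since $\mathcal U$ and $\mathcal V$ are open, Lemma~\ref{lem:flat} lets us assume that their first return maps are integrable near them.

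The disks $W_j=\phi_0^j(W_0)$ have the same small area, and their boundaries are minimal sets of $\phi_0^n$. Hence any two of them are equal or disjoint. Let $M$ be the number of distinct ones, and let $W=W_0\cup\dots\cup W_{M-1}$. The map $\phi_0^M$ preserves $W_0$ and permutes the fixed points of $\phi_0^n$ in it, preserving traces. So it fixes each $w_i$, and it is the first return map there.

\underline{Moving area.} Extend $\phi_0^n|_{W_0}$ to a Hamiltonian diffeomorphism $A_0$ supported in a slightly larger disk, whose first $M$ images under $\phi_0$ are still disjoint. These $M$ disks lie in the interior of a larger disk, and hence in a symplectically embedded square $\Omega$. Define $\xi$, $h_\varepsilon$ and $A_\varepsilon$ as above, using the charts in which $\phi_0^M$ is integrable. Then $\xi$ is $\phi_0^M$-invariant. Put
$$\tilde h_\varepsilon=\prod_{j=0}^{M-1}\phi_0^jh_\varepsilon\phi_0^{-j},\qquad
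\tilde A_\varepsilon=\prod_{j=0}^{M-1}\phi_0^jA_\varepsilon\phi_0^{-j},\qquad
\phi_\varepsilon=\tilde h_\varepsilon\phi_0\tilde h_\varepsilon^{-1}.$$
The form $\tilde h_\varepsilon^*\omega$ is $\phi_0$-invariant, so $\phi_\varepsilon$ preserves $\omega$. It differs from $\phi_0$ only inside the disks $W_j$, so it is Hamiltonian. For small $\varepsilon$ it lies in $\mathcal U$.

On $W$ we have $\phi_\varepsilon^n=\tilde A_\varepsilon$. Outside $W$, neither $\phi_\varepsilon$ nor $\tilde A_\varepsilon$ depends on $\varepsilon$. Therefore
$$\phi_0^{-nN}\phi_\varepsilon^{nN}=\tilde A_0^{-N}\tilde A_\varepsilon^N\qquad\text{for all }N\ge1.$$
The factors of $\tilde A_\varepsilon$ commute. They are conjugate in $\Ham_c(\Omega)$, because any two symplectic embeddings of a closed disk into $\Omega$ are Hamiltonian isotopic. So $\Phi_q(\tilde A_\varepsilon)=M\Phi_q(A_\varepsilon)$.

By Proposition~\ref{prop:poly}, $\Phi_q(\tilde A_\varepsilon)\ne\Phi_q(\tilde A_0)$ for all small $\varepsilon\neq0$. By Theorem~\ref{thm:C}, $\phi_0^n$ or $\phi_\varepsilon^n$ has positive escape rate. By Lemma~\ref{lem:esc}, so does $\phi_0$ or $\phi_\varepsilon$. This proves (2).

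Together with Proposition~\ref{prop:C1} below, (2) shows that $\mathcal E$ is $C^1$-dense. It is then Hofer-dense as well, which proves (1). \qed

\begin{proof}[Proof of the Corollary]
Embed the surface in a closed surface $S$, and rescale so that $S$ has area one. Rescaling does not affect whether the escape rate is positive. Extension by the identity preserves entropy and does not increase Hofer distances, so it does not increase the escape rate. It therefore suffices to show that the $C^\infty$-open set of maps whose extension lies in $\mathcal E$ is dense.

Every map in the group is the identity near the boundary, so it has a non-hyperbolic fixed point $w$ in the interior. All perturbations in the proof above are supported in a small disk around $w$. Hence they stay in the group.
\end{proof}

\section{Appendix}
The following statement is a Hamiltonian version of a theorem of Newhouse \cite{Ne}. We include a proof, in the spirit of Ma\~n\'e \cite{Ma}, because we need perturbations with zero flux.

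\begin{prop}\label{prop:C1}
The maps with a non-hyperbolic periodic point are $C^1$-dense in $\Ham(S)$.
\end{prop}
\begin{proof}
Suppose that some non-empty $C^1$-open set contains no such map. By Asaoka and Irie \cite{AI}, it contains a map $f$ with dense periodic points. Fix a metric with area form $\omega$, and let $R_\theta$ be the rotation of the tangent planes by the angle $\theta$.

Along any periodic orbit we can replace $Df$ by $R_\theta Df$ through a Hamiltonian perturbation of $C^1$-size $O(|\theta|)$. To do so, use cut-off quadratic Hamiltonians on tiny disks around the points of the orbit; their $C^1$-effect does not depend on the scale. Hence there is $\varepsilon>0$ such that $R_\theta Df$ is hyperbolic over every periodic orbit for $|\theta|\le2\varepsilon$.

For a periodic point $z$, let $E^u_\theta(z)$ and $E^s_\theta(z)$ be the unstable and stable lines of this cocycle. Both satisfy $E_\theta(fz)=R_\theta Df(z)E_\theta(z)$. Differentiating in $\theta$, we see that their angular velocities satisfy
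$$a(fz)=1+\kappa(z)\,a(z),$$
where $\kappa(z)>0$ is the derivative of the projective action of $Df(z)$ at the line. The product of $\kappa$ over the orbit is less than one for $E^u$ and greater than one for $E^s$. Solving the recursion gives $a\ge1$ for $E^u$ and $a<0$ for $E^s$. The two lines never meet, so $E^u_\theta(z)$ turns by less than $\pi$ as $\theta$ runs through $[-2\varepsilon,2\varepsilon]$.

It follows that the projective interval $I(z)=\{E^u_\theta(z)\mid|\theta|\le\varepsilon\}$ has length between $2\varepsilon$ and $\pi-2\varepsilon$. Since $Df(z)E^u_\theta(z)=R_{-\theta}E^u_\theta(fz)$, its image under $Df(z)$ is $I(fz)$ shortened by $\varepsilon$ at both ends. Thus $Df$ contracts the Hilbert metrics of these intervals by a factor less than one that depends only on $\varepsilon$. The length of $Df^n(z)I(z)$ therefore decays exponentially, uniformly in $z$. This length is at least $2\varepsilon\|Df^n(z)\|^{-2}$.

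We conclude that $\|Df^n(z)\|\ge c\,e^{cn}$ for some $c>0$ and all periodic $z$. By density this holds for all $z\in S$. For a two-dimensional area-preserving cocycle, such uniform growth implies uniform hyperbolicity \cite{Yc}. So $f$ is Anosov. But no Anosov diffeomorphism of a surface is homotopic to the identity \cite{Fr}.
\end{proof}

\end{document}
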